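\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Scrambling in the Hubbard model]{Many-body chaos and its kinetic equation\\ for the weakly coupled Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

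\begin{document}

\begin{abstract}
We consider the Hubbard model on $\Z^d$, $d\ge3$, at infinite temperature and with a small coupling $\lambda$. We follow a fermion operator in the Heisenberg picture over times and distances of order $\lambda^{-2}$. We prove that in the limit $\lambda\to0$, and for all kinetic times, its out-of-time-order correlations with macroscopic perturbations are governed by the nonlinear kinetic equation of Fisher--KPP type predicted by Aleiner, Faoro and Ioffe. The same equation gives the full law of the size of the operator. Moreover, we show that in this limit the typical size grows like $e^{\kappa\lambda^2t}$, where $\kappa>0$ is the top eigenvalue of an explicit collision operator, and that the sum of the squared anticommutators grows at least as fast. This establishes a quantum Lyapunov regime for a local, translation invariant Hamiltonian, without noise, disorder or a large number of flavours.
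\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the evolution $O(t)=e^{itH}Oe^{-itH}$ of a single fermion operator under the Hubbard Hamiltonian
\begin{equation}\label{H}
H=-\sum_{|x-y|=1}\ \sum_{s=\uparrow,\downarrow}c^*_{xs}c_{ys}
+2\lambda\sum_{x}\big(n_{x\uparrow}-\tfrac12\big)\big(n_{x\downarrow}-\tfrac12\big),
\end{equation}
where $x,y\in\Z^d$, $d\ge 3$, and $n_{xs}=c^*_{xs}c_{xs}$. Averages are taken in the state of infinite temperature. The operator $O(t)$ can be expanded in products of Majorana generators, and the squared coefficients define a probability law for the number of factors, called the \emph{size} of $O(t)$ (see \cite{RSS,QS}). The mean size is a sum of out-of-time-order correlators, that is, of squared anticommutators of $O(t)$ with the generators.

Since \cite{LO,MSS}, the exponential growth of these quantities has been used as a definition of many-body quantum chaos. On a lattice with finitely many states per site, the Lieb--Robinson bound forces the mean size to grow at most polynomially in the long run (see \cite{KGP}). An exponential regime can thus only be defined through a limit. We take three limits, in the following order:
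\begin{itemize}
\item Infinite volume. We work directly on $\Z^d$.
\item Weak coupling, \emph{i.e.} $\lambda\to0$, with $\tau=\lambda^2t$ fixed and lengths measured in units of $\lambda^{-2}$.
\item Large kinetic time, \emph{i.e.} $\tau\to\infty$.
\end{itemize}

For weakly interacting fermions, Aleiner, Faoro and Ioffe \cite{AFI} predicted that scrambling is described by a nonlinear kinetic equation with an unstable stationary state. In our setting its scalar form is
\begin{equation}\label{KPP}
\partial_\tau F(k)=v(k)\cdot\nabla_xF(k)+\int\big(F(k_1)F(k_2)F(k_3)-F(k)\big)\,\dd\sigma_k ,
\end{equation}
where $F=F(\tau,x,k)$, $v$ is the group velocity, and $\sigma_k$ is a measure on the resonant manifold $k=k_1+k_2+k_3$, $\omega(k)=\omega(k_1)+\omega(k_2)+\omega(k_3)$. The Lyapunov exponent should be the growth rate of the linearization at $F=1$, in agreement with the ladder summations of \cite{St,GSS}.

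Our main result proves this prediction. Let $\Gamma(z)$ multiply each Majorana factor located at $x$ by $z(\lambda^2x)$, where $z$ is continuous and $|z|\le1$. If $O$ is a Majorana generator at the origin, then
\begin{equation}\label{res1}
\forall\,\tau\ge0,\qquad
\lim_{\lambda\to0}\ \tr\Big(O(\tfrac{\tau}{\lambda^2})^*\,\Gamma(z)\big[O(\tfrac{\tau}{\lambda^2})\big]\Big)=\int_{\T^d}F(\tau,0,k)\,\dd k ,
\end{equation}
where $F$ solves \eqref{KPP} with $F(0)=z$. Theorem \ref{th1} is a matrix version of \eqref{res1}. It covers the correlators $\tr(O(t)^*WO(t)W^*)$ in which $W$ is a slowly varying gauge rotation. We add some comments.
\begin{itemize}
\item The starting point is the method by which Faou \cite{Faou} derived the linearized wave kinetic equation for three-wave systems with phase noise. The $L^2$ norm of a perturbation of an invariant Gaussian measure cannot increase. By orthogonality of the monomials this controls the whole hierarchy of moments for all times, and the hierarchy can then be closed by iterating Duhamel's formula. Here the trace replaces the Gaussian measure, and the perturbation is the operator $O(t)$.
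\item In \cite{Faou} the higher moments are remainders, which the noise makes small. Here there is no noise, the higher components are of order one, and they are what we want to compute. This is why an $L^2$ method produces a nonlinear equation.
\item The noise is replaced by dispersion. The main new estimate is Proposition \ref{apriori}. It combines the conserved $L^2$ norm with Kato smoothing to bound the total amount of triple encounters in the exact dynamics, uniformly in $\lambda$ and polynomially in the size. With it the hierarchy can be cut at a level independent of $\lambda$, and no expansion in Feynman graphs is needed.
\end{itemize}

The second result, Theorem \ref{th2}, concerns the growth. There is an explicit $\kappa>0$ such that, in the limit $\lambda\to0$, the size of $O(\tau/\lambda^2)$ is of order $e^{\kappa\tau}$ with probability close to one, uniformly in $\tau$. Furthermore
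\begin{equation}\label{res2}
\liminf_{\lambda\to0}\ \sum_{x,\alpha}\tr\big|\{\gamma_{x\alpha},O(\tfrac{\tau}{\lambda^2})\}\big|^2\ \ge\ c\,e^{\kappa\tau},
\end{equation}
where the $\gamma_{x\alpha}$ are the Majorana generators. We do not prove the matching upper bound in \eqref{res2}, see Remark \ref{rk}.

The rigorous results on operator growth for Hamiltonian systems are mainly upper bounds: see the review \cite{CLY}, and \cite{Lucas} for the SYK model. The growth itself has been computed in random circuits \cite{NVH,KRPS}, and by formal large-$N$ methods \cite{RSS,QS}. For weakly interacting lattice fermions, the recent works \cite{ZMT,AHLT} control the effect of the interaction from above. The closest results at the kinetic time are those of Lukkarinen and Spohn \cite{LS1,LS2} and of Madsen, Nam, Spohn and Tran \cite{MNST}. They concern equilibrium two-point functions, which see only the component of size one of $O(t)$. Long kinetic times were reached for waves by Deng and Hani \cite{DH}, and $L^2$ methods near equilibrium were developed for hard spheres in \cite{BGS}. These works do not deal with out-of-time-order quantities. As far as we know, neither \eqref{KPP} nor an exponential lower bound such as \eqref{res2} had been derived from a non-random local Hamiltonian.

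Several tools are classical. Lemma \ref{kato} is Kato's smoothing estimate \cite{Kato}, and Lemma \ref{retard} follows the scheme of Iorio and O'Carroll \cite{IO} for weakly coupled $N$-body systems. The approximate solution of Section \ref{secduh} is of Weisskopf--Wigner type \cite{WW}, with the self-energy put into the propagator as in \cite{EY}. The link between \eqref{KPP} and branching is that of McKean \cite{McK}, and the martingale argument of Section \ref{secgrowth} goes back to Kesten and Stigum \cite{KS}.

\section{The model in Majorana variables}

Let $0<\lambda\le1$. The derivation $i[H,\cdot\,]$ generates a strongly continuous group of automorphisms $O\mapsto O(t)$ of the CAR algebra over $\Z^d\times\{\uparrow,\downarrow\}$. We will use the Lieb--Robinson bound in the following form (see \cite{NSY}). There is $v_0$ such that, for every local $O$, the distance in norm from $O(t)$ to the elements supported in $\{|x|\le v_0|t|+R\}$ tends to $0$ as $R\to\infty$, uniformly in $t$ and $\lambda$.

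\subsection{The free evolution}
We set $a_{xs}=i^{x_1+\dots+x_d}c_{xs}$, and we write
\[
a_{x\uparrow}=\tfrac12(\gamma_{x1}+i\gamma_{x2}),\qquad a_{x\downarrow}=\tfrac12(\gamma_{x3}+i\gamma_{x4}).
\]
The $\gamma_{x\alpha}$ are self-adjoint, have square $1$, and anticommute. For $f\in\h:=\ell^2(\Z^d;\C^4)$ let $\gamma(f)=\sum f_\alpha(x)\gamma_{x\alpha}$ and $\hat f(k)=\sum_xe^{-ik\cdot x}f(x)$. The measure $\dd k$ on $\T^d=(\R/2\pi\Z)^d$ has mass one.

Let $u_1,\dots,u_d$ be the unit vectors of $\Z^d$. For $\lambda=0$ we find $\dot\gamma_{x\alpha}=\sum_j(\gamma_{x+u_j,\alpha}-\gamma_{x-u_j,\alpha})$. Hence $\gamma(f)(t)=\gamma(U(t)f)$, where $U(t)$ is the Fourier multiplier $e^{-it\omega(k)}$ with
\[
\omega(k)=2\sum_{j=1}^d\sin k^{(j)},\qquad k=(k^{(1)},\dots,k^{(d)}).
\]
We set $v=\nabla\omega$. The kernel of $U(t)$ is the real function $p_t(x)=\prod_jJ_{x_j}(2t)$, where $J_r$ is the Bessel function. We also write $U(t)$ for its tensor powers, and $\A_0=-i\sum_j\omega(k_j)$ for their generator.

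\subsection{The interaction}
With $\Lambda_x=\gamma_{x1}\gamma_{x2}\gamma_{x3}\gamma_{x4}$, the interaction in \eqref{H} equals $-\frac\lambda2\sum_x\Lambda_x$. Let $\gamma_S$ be the ordered product over a finite set $S$ of indices $(x,\alpha)$. Then
\begin{equation}\label{comm}
i\big[-\tfrac\lambda2\Lambda_x,\gamma_S\big]=
\begin{cases}-i\lambda\Lambda_x\gamma_S&\text{if $S$ has one or three indices at $x$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular a factor $\gamma_{x\alpha}$ which is alone at its site is replaced by $i\lambda\gamma_{x\alpha}\Lambda_x$, a product of the three other generators at $x$. We encode this by the isometries $\iota:\C^4\to(\C^4)^{\otimes3}$ and $V:\h\to\h^{\otimes3}$ given by
\[
\iota e_\alpha=\frac{i}{\sqrt6}\sum_{\beta_1,\beta_2,\beta_3}\epsilon_{\alpha\beta_1\beta_2\beta_3}\,e_{\beta_1}\otimes e_{\beta_2}\otimes e_{\beta_3},
\qquad V(\delta_x\otimes e)=\delta_x^{\otimes3}\otimes\iota e,
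\]
where $\epsilon$ is the totally antisymmetric symbol.

\section{The invariant state and the hierarchy}

The CAR algebra has a unique tracial state $\tr$, which is therefore invariant under the dynamics. It is the Gibbs state at infinite temperature and half filling. The monomials $\gamma_S$ are orthonormal for the scalar product $\tr(O^*O')$. We identify a product of $n$ distinct generators with the corresponding normalized Slater determinant. The completion of the algebra is then
\[
\F=\bigoplus_{n\ge0}\F_n,\qquad \F_n=\text{antisymmetric subspace of }\h^{\otimes n}.
\]
We call $n$ the size, and we refer to the tensor factors as particles. On $\F_n$ we define
\[
b\psi=\sqrt n\,\psi\in\h\otimes\F_{n-1},\qquad
B\psi=\tbinom n3^{1/2}(V^*\otimes1)\psi\in\h\otimes\F_{n-3},
\]
with $B=0$ for $n<3$. The components of $b$ are the usual annihilation operators, and those of $B$ annihilate three particles at one site.

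Throughout the paper $f\in\h$ is a fixed unit vector, and $\psi(t)=\sum_n\psi_n(t)\in\F$ is the vector representing $\gamma(f)(t)$. Only odd $n$ occur, and we set $\psi_{-1}=0$.

\begin{proposition}\label{hier}
The dynamics acts on $\F$ as a unitary group. Its generator $\A$ has every $\F_n$ in its domain, and $\A=\A_0+\lambda(B^*b-b^*B)$ on these spaces. In particular
\begin{equation}\label{eqhier}
\sum_n\|\psi_n(t)\|^2=1,\qquad
\dot\psi_n=\A_0\psi_n+\lambda B^*b\,\psi_{n-2}-\lambda b^*B\,\psi_{n+2}.
\end{equation}
\end{proposition}
\begin{proof}
Unitarity is the invariance of the trace. The hopping term acts by Bogoliubov automorphisms and gives $\A_0$. In \eqref{comm}, the case of one index at $x$, summed over $x$, gives $\lambda B^*b$. The case of three indices gives minus its adjoint, because a commutator with $i\Lambda_x$ is skew-adjoint. This proves the formula on monomials. It defines a bounded operator on each $\F_n$ and $\A$ is closed, so it holds on $\F_n$. Testing $\psi(t)$ against $\F_n$ gives \eqref{eqhier}.
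\end{proof}

The first identity in \eqref{eqhier} plays the role of the a priori bound of \cite[Proposition 2]{Faou}.

We need one more notation. For a triple $J\subset\{1,\dots,n\}$, let $V_J:\h^{\otimes(n-2)}\to\h^{\otimes n}$ be the operator $V\otimes1$, followed by the shuffle that moves the first three factors to the positions $J$, and multiplied by the sign of this shuffle. We always write $I=\{1,2,3\}$, so that $V_I=V\otimes 1$. For $g\in\h\otimes\F_{n-3}$, the tensor $V_Ig$ is antisymmetric within $I$ and within its complement. Hence
\begin{equation}\label{Bstar}
B^*g=\tbinom n3^{-1/2}\sum_JV_Jg .
\end{equation}

\section{Kinetic equation and main results}\label{secmain}

For $k,k_1,k_2\in\T^d$ we set $k_3=k-k_1-k_2$ and $\Omega=\omega(k)-\omega(k_1)-\omega(k_2)-\omega(k_3)$. The collision measure and the collision frequency are
\begin{equation}\label{sigma}
\dd\sigma_k=\lim_{\eta\downarrow0}\frac{2\eta}{\Omega^2+\eta^2}\,\dd k_1\dd k_2,\qquad \nu(k)=\int\dd\sigma_k .
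\end{equation}
Lemma \ref{lemsigma} shows that this weak limit exists and is continuous in $k$, and that $\nu>0$. The measure $\sigma_k$ is symmetric in $(k_1,k_2,k_3)$. For functions of $(x,k)$ with values in the $4\times4$ matrices we define
\[
\Q(F,G,G')(x,k)=\int\iota^*\big(F(x,k_1)\otimes G(x,k_2)\otimes G'(x,k_3)\big)\iota\ \dd\sigma_k .
\]
The kinetic equation is
\begin{equation}\label{kin}
\partial_\tau F=(v\cdot\nabla_x-\nu)F+\Q(F,F,F),\qquad F(0,x,k)=z(x),
\end{equation}
understood in integral form along the lines $x+\tau v(k)$. For scalar $z$ it reduces to \eqref{KPP}.

We associate with \eqref{kin} a branching process. A particle with momentum $k$ moves with velocity $v(k)$. At rate $\nu(k)$ it is replaced by three particles at the same place, with momenta of law $\sigma_k/\nu(k)$. Let $N_\tau$ be the number of particles and $(X_i,K_i)$ their positions and momenta. We write $\Prob_k$ for the law of the process started at $(0,k)$, and $\Prob=\int\Prob_k|\hat f(k)|^2\dd k$. By comparison with the process that branches at the constant rate $\max\nu$,
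\begin{equation}\label{mom}
\sup_k\,\sup_{\tau\le T}\ \E_kN_\tau^{\,p}<\infty\qquad\text{for all }p,T<\infty .
\end{equation}

Let $z$ be continuous with $\|z(x)\|\le1$. For odd $n$ we define $F_n$ recursively by
\begin{equation}\label{Fn}
\partial_\tau F_n=(v\cdot\nabla_x-\nu)F_n+\sum_{n_1+n_2+n_3=n}\Q(F_{n_1},F_{n_2},F_{n_3}),
\end{equation}
with $F_1(0)=z$ and $F_n(0)=0$ for $n>1$. For $z=1$, conditioning on the first branching gives $F_n=\Prob_k(N_\tau=n)$. In general $\|F_n\|\le\Prob_k(N_\tau=n)$ by induction. Thus $F=\sum F_n$ is a global solution of \eqref{kin} with $\|F\|\le1$, and it is the only bounded one by Gr\"onwall's lemma. For scalar $z$, the same conditioning gives
\begin{equation}\label{mckean}
F(\tau,0,k)=\E_k\prod_{i\le N_\tau}z(X_i(\tau)).
\end{equation}

On the microscopic side, let $\Gamma(z)$ act on $\F_n$ as the $n$-th tensor power of the multiplication by $z(\lambda^2x)$. We define the \emph{echo}
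\[
\mathcal E^\lambda(\tau;z)=\big\langle\psi(\tau/\lambda^2),\Gamma(z)\psi(\tau/\lambda^2)\big\rangle .
\]

\begin{theorem}\label{th1}
Let $d\ge3$, let $z$ be a continuous function on $\R^d$ with values in the $4\times4$ matrices of norm at most $1$, and let $F$ be the solution of \eqref{kin}. Then for every $\tau\ge0$,
\begin{equation}\label{eqth1}
\lim_{\lambda\to0}\mathcal E^\lambda(\tau;z)=\int_{\T^d}\big\langle\hat f(k),F(\tau,0,k)\hat f(k)\big\rangle\,\dd k .
\end{equation}
Moreover $\|\psi_n(\tau/\lambda^2)\|^2\to\Prob(N_\tau=n)$ for every $n$.
\end{theorem}

Writing $F=1-m$ in \eqref{KPP} and keeping the linear terms, we obtain
\begin{equation}\label{lin}
\partial_\tau m=v\cdot\nabla_xm+(3\K-\nu)m,\qquad \K m(k)=\int m(k_1)\,\dd\sigma_k .
\end{equation}
In the linearized Boltzmann operator for the charge, the three gain terms would carry the signs $+,+,-$. Here they add up, and this causes the instability. The quantity to be compared with \eqref{lin} is
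\[
\mathcal C^\lambda(t,x)=\frac14\sum_{\alpha=1}^4\tr\big|\{\gamma_{x\alpha},\gamma(f)(t)\}\big|^2 .
\]

\begin{theorem}\label{th2}
Let $d\ge3$. The operator $3\K-\nu$ is self-adjoint on $L^2(\T^d)$. The top $\kappa$ of its spectrum is an eigenvalue, and
\[
0<2\int_\R\Big(\sum_{r\in\Z}J_r(2t)^4\Big)^d\dd t\le\kappa\le2\max\nu .
\]
\begin{enumerate}
\item[(i)] For every $\eta>0$ there is $R$ such that for all $\tau\ge0$,
\[
\lim_{\lambda\to0}\ \sum_{R^{-1}e^{\kappa\tau}\le n\le Re^{\kappa\tau}}\|\psi_n(\tau/\lambda^2)\|^2\ \ge\ 1-\eta .
\]
\item[(ii)] Let $g\ge0$ be bounded and continuous on $\R^d$, and let $m$ solve \eqref{lin} with $m(0)=g$. Then for all $\tau\ge0$,
\[
\lim_{\theta\downarrow0}\lim_{\lambda\to0}\frac{1-\mathcal E^\lambda(\tau;e^{-\theta g})}{\theta}
=\int m(\tau,0,k)|\hat f(k)|^2\dd k
\le\liminf_{\lambda\to0}\sum_xg(\lambda^2x)\,\mathcal C^\lambda(\tau/\lambda^2,x).
\]
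For $g=1$ the middle term lies between $c\,e^{\kappa\tau}$ and $c^{-1}e^{\kappa\tau}$, where $c>0$ depends only on $d$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rk}
Theorem \ref{th1} gives convergence in law of the size. We do not exclude that components of vanishing weight and very large size contribute to its mean. This is why the last relation in (ii) is an inequality. We expect it to be an equality.
\end{remark}

\section{Examples of out-of-time-order correlators}

The first example is a four-point function with a unitary perturbation.

\begin{corollary}
Let $\theta$ be real, continuous and compactly supported on $\R^d$, and let $W=\exp\big(i\sum_x\theta(\lambda^2x)(n_{x\uparrow}+n_{x\downarrow})\big)$. Then, with $t=\tau/\lambda^2$,
\[
\lim_{\lambda\to0}2\tr\big(c_{0\uparrow}(t)^*\,W\,c_{0\uparrow}(t)\,W^*\big)=\int G(\tau,0,k)\,\dd k,
\]
where $G(0,x,k)=e^{-i\theta(x)}$ and
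\[
\partial_\tau G=v\cdot\nabla_xG+\int\big(G(k_1)G(k_2)\overline{G(k_3)}-G(k)\big)\,\dd\sigma_k .
\]
\end{corollary}
\begin{proof}
Use the orthonormal basis of $\C^4$ that corresponds to $a_\uparrow,a_\downarrow,a_\uparrow^*,a_\downarrow^*$. Conjugation by $W$ is a Bogoliubov automorphism, and acts as $\Gamma(z)$ with $z=\mathrm{diag}(e^{-i\theta},e^{-i\theta},e^{i\theta},e^{i\theta})$. The interaction turns $a_\uparrow$ into a multiple of $(n_\downarrow-\frac12)a_\uparrow$. Hence $\iota a_\uparrow$ is proportional to $a_\uparrow\wedge a_\downarrow\wedge a_\downarrow^*$, and similarly for the other basis vectors. By the symmetry of $\sigma_k$, the matrix $\mathrm{diag}(G,G,\overline G,\overline G)$ solves \eqref{kin}. We apply Theorem \ref{th1} with $\gamma(f)=\sqrt2\,c_{0\uparrow}$.
\end{proof}

The second example is $z=e^{-\theta}$ with a constant $\theta>0$. Then $\Gamma(z)$ is the channel that erases each Majorana mode independently with probability $1-e^{-\theta}$. The echo measures how well the evolution can be reversed after this error, and by \eqref{mckean} it converges to $\E\,e^{-\theta N_\tau}$. By Theorem \ref{th2}(i), for small $\theta$ this limit falls from $1$ to $0$ at
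\[
\tau=\kappa^{-1}\log(1/\theta)+\mathcal O(1),
\]
which is the logarithmic law expected for the scrambling time.

\section{Dispersion and the resonant manifold}

From now on $T>0$ is fixed, $T_\lambda=T/\lambda^2$, and $\jp t=1+|t|$. Until the end of Section \ref{secapriori}, the constants $C$ depend only on $d$ and $T$ unless we say otherwise.

\begin{lemma}\label{disp}
For all $t\in\R$,
\begin{equation}\label{eqdisp}
\|p_t\|_{\ell^\infty}\le C\jp t^{-1},\qquad\|p_t\|_{\ell^3}^3\le C\jp t^{-3/2},\qquad\|p_t\|_{\ell^4}^2\le C\jp t^{-5/4}.
\end{equation}
Consequently the self-energy
\[
\Theta(k)=\int_0^\infty e^{it\omega(k)}\,\widehat{p_t^3}(k)\,\dd t
\]
is continuous. The kernel $q_t$ of $U_\lambda(t):=e^{-t(i\omega+\lambda^2\Theta)}$ also satisfies \eqref{eqdisp} for $0\le t\le T_\lambda$.
\end{lemma}
\begin{proof}
We use three classical bounds, valid for $r\in\Z$ (see \cite{Landau,Kras}). First, $|J_r(s)|\le C\jp s^{-1/3}$. Second, $|J_r(s)|\le C|s^2-r^2|^{-1/4}$ when $||r|-|s||\ge1$. Third, $|J_r(s)|\le|s/2|^{|r|}/|r|!$, which is exponentially small in $|r|$ for $|r|\ge2|s|$. Together they give $\sum_r|J_r(s)|^3\le C\jp s^{-1/2}$. As $d\ge3$, the first two estimates in \eqref{eqdisp} follow. The third comes from $\|p\|_{\ell^4}^4\le\|p\|_{\ell^\infty}\|p\|_{\ell^3}^3$.

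Now let $(r,a)$ be $(\infty,1)$ or $(3,\frac12)$. Suppose that a multiplier $\mu$ satisfies $\|\mu p_t\|_{\ell^r}\le C_\mu\jp t^{-a}$ for all real $t$. Since $\Theta\mu p_t=\int_0^\infty p_u^3*(\mu p_{t-u})\,\dd u$, Young's inequality gives
\[
\|\Theta\mu p_t\|_{\ell^r}\le CC_\mu\int_0^\infty\jp u^{-3/2}\jp{t-u}^{-a}\dd u\le C_0C_\mu\jp t^{-a}.
\]
Summing the series of $e^{-\lambda^2t\Theta}$, we obtain the bounds for $q_t$ with an extra factor $e^{C_0T}$.
\end{proof}

\begin{lemma}\label{lemsigma}
The limit \eqref{sigma} exists and is weakly continuous in $k$. For a trigonometric polynomial $g(k_1,k_2,k_3)$,
\begin{equation}\label{sigmat}
\int g\,\dd\sigma_k=\int_\R\dd t\int g\,e^{it\Omega}\,\dd k_1\dd k_2 ,
\end{equation}
and $\nu=2\operatorname{Re}\Theta$. If $h\ge0$ is continuous and not identically zero, then $\K h(k)>0$ for every $k$. In particular $\nu=\K1>0$.
\end{lemma}
\begin{proof}
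For $g=e^{i(r_1\cdot k_1+r_2\cdot k_2+r_3\cdot k_3)}$, the inner integral in \eqref{sigmat} is
\[
e^{it\omega(k)}\sum_xe^{-ik\cdot x}p_t(x+r_1)p_t(x+r_2)p_t(x+r_3)=\mathcal O(\jp t^{-3/2}).
\]
The Lorentzian in \eqref{sigma} equals $\int e^{-\eta|t|+it\Omega}\dd t$. Hence its integral against $g$ converges to \eqref{sigmat}, uniformly in $k$. The measures are positive and have bounded mass, so the convergence and the continuity extend to all continuous $g$. Taking $g=1$ gives $\nu=2\operatorname{Re}\Theta$.

For the last statement, choose $k'$ with $h(k')>0$ and $v(k')\ne v(k)$. Since $\omega$ is odd, at the point $(k_1,k_2,k_3)=(k',k,-k')$ we have $\Omega=0$ and $\nabla_{k_2}\Omega=v(k')-v(k)\neq0$. By the co-area formula, $\sigma_k$ has a positive density on the resonant manifold near this point.
\end{proof}

We also write $U_\lambda(t)$ for the tensor powers. They are contractions for $t\ge0$, since $\operatorname{Re}\Theta\ge0$.

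\section{Smoothing and the a priori bound}\label{secapriori}

Fix an even function $\chi_0\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. For $0<\delta\le\frac14$ and $k\in\T^d$ we set $\chi_\delta(k)=\chi_0(\delta^{-1}\sin k^{(1)})$. This function is supported on a set of measure $\mathcal O(\delta)$, and the $\ell^1$ norm of its Fourier coefficients is bounded uniformly in $\delta$.

\begin{lemma}\label{kato}
Let $J$ be a triple. Let $\chi$ be the multiplier $\chi_\delta(k_i)$ with $i\in J$, or $\chi_\delta(k_i+k_j)$ with $i\in J$ and $j\ne i$. We also allow $\chi=1$, with $\delta=1$. Then, with $C$ independent of $n$,
\begin{equation}\label{eqkato}
\int_\R\|V_J^*\chi U(t)\Psi\|^2\dd t\le C\delta^{1/3}\|\Psi\|^2,\qquad
\Big\|\int_\R\chi U(s)V_Jg(s)\,\dd s\Big\|\le C\delta^{1/6}\|g\|_{L^2(\R)} .
\end{equation}
The second bound also holds for $\int_0^t\chi U_\lambda(s)V_Jg(s)\,\dd s$ when $t\le T_\lambda$, with a constant depending on $n$. The same is true if some particles outside $J$ are not propagated.
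\end{lemma}
\begin{proof}
The operator $V_J^*\chi^2U(t)V_J$ is a multiplier in the total momentum $k$ of $J$ and in the momenta outside $J$. When these are fixed, $\chi$ is a translate of $\chi_\delta$ in one momentum of $J$. Indeed, if $i,j\in J$, then $k_i+k_j$ is $k$ minus the third momentum. The multiplier is therefore $\mathcal O(\delta)$ by the size of the support. It is also, up to a phase, the Fourier transform of $(\chi^2p_t)\,p_t^2$, so it is $\mathcal O(\|p_t\|_{\ell^3}^3)$. Since $\int\min(\delta,\jp t^{-3/2})\,\dd t\le C\delta^{1/3}$, expanding the square and applying Schur's test gives the second bound in \eqref{eqkato}. The first follows by duality.

For $U_\lambda$, write $U_\lambda(s)=U(s)\exp(-\lambda^2s\sum_j\Theta(k_j))$ and expand the exponential. The multipliers come out of the integral, and the powers of $\lambda^2s\le T$ are absorbed in $g$.
\end{proof}

We next describe $V_I^*KV_J$ for $J\ne I$, where $K=K_1\otimes\dots\otimes K_n$. Each $K_i$ is the convolution with a scalar kernel $\mathsf k_i$ times a constant matrix, both of operator norm at most $1$. For a set $S$ of particles, $K_S$ denotes the product of the factors in $S$. The factors in $I\setminus J$ commute with $V_J$, and the factors outside $I$ commute with $V_I^*$. Up to a relabelling of the particles, this gives
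\begin{equation}\label{disj}
V_I^*KV_J=\pm K_{I^c}V_J\,V_I^*K_I\qquad\text{if }I\cap J=\emptyset .
\end{equation}
If $I\cap J$ has one or two elements, then
\begin{equation}\label{over}
\|V_I^*KV_Jg\|^2\le\sum_{x,y}\ \prod_{i\in I\cap J}|\mathsf k_i(x-y)|^2\ \big\|(K_{I\setminus J}\,g)(y;x)\big\|^2 .
\end{equation}
Here $(y;x)$ denotes the restriction in which the particle split by $V_J$ is at $y$ and the particles of $I\setminus J$ are all at $x$. To see \eqref{over}, first remove the contraction $K_{I^c}$, which acts last. The common particles then travel from $y$ to $x$. The particles of $J\setminus I$ remain at $y$, so different values of $y$ give orthogonal contributions.

\begin{lemma}\label{retard}
For each $J$, the map $g\mapsto\int_0^\infty V_I^*U(u)V_Jg(\,\cdot-u)\,\dd u$ is bounded on $L^2(\R;\h^{\otimes(n-2)})$, uniformly in $n$ and $J$.
\end{lemma}
\begin{proof}
If $J=I$, the kernel has norm at most $\|p_u\|^3_{\ell^3}$. If $|I\cap J|=2$, it has norm at most $\|p_u\|_{\ell^\infty}^2$ by \eqref{over}. Both are integrable.

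If $I\cap J=\emptyset$, we use \eqref{disj} and the second bound of \eqref{eqkato}. The squared norm of the output at time $t$ is at most $C\int_0^\infty\|V_I^*U_I(u)g(t-u)\|^2\dd u$. We integrate in $t$ and apply the first bound of \eqref{eqkato}.

There remains the case $I\cap J=\{i\}$, where \eqref{over} gives only $\jp u^{-1}$. Bounded values of $u$ are harmless. We cut the others with a dyadic partition of unity $\zeta(2^{-j}u)$, where $j\ge0$ and $\zeta\in C_c^\infty(0,\infty)$. In the $j$-th piece we insert $1=\chi+(1-\chi)$, with $\chi=\chi_\delta(k_i)$ and $\delta=2^{-2-j/4}$.

For the part with $\chi$, note that by Lemma \ref{kato} the map $g\mapsto V_I^*U(t)\int_\R\chi U(-s)V_Jg(s)\,\dd s$ has norm at most $C\delta^{1/6}$ on $L^2(\R)$. The factor $\zeta(2^{-j}(t-s))$ is a superposition of functions $e^{iE(t-s)}$, with total mass independent of $j$. So this part has norm at most $C\delta^{1/6}$.

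On the support of $1-\chi$ we have $|\sin k_i^{(1)}|\ge\delta$. By van der Corput's lemma in the first coordinate, the kernel of $(1-\chi)U(u)$ for the particle $i$ is bounded by $C(\delta u)^{-1/2}u^{-2/3}$. By \eqref{over}, this part has norm at most $C\delta^{-1/2}2^{-j/6}$.

Both bounds are $\mathcal O(2^{-j/24})$, and we can sum over $j$.
\end{proof}

We now turn to the exact solution. The trivial bound on the quantity below is $n^{3/2}\sqrt T/\lambda$.

\begin{proposition}\label{apriori}
For all $n\ge3$ and $0<\lambda\le1$, we have $y_n:=\|B\psi_n\|_{L^2(0,T_\lambda)}\le Cn^7$.
\end{proposition}
\begin{proof}
We split $\psi_n=\psi^\sharp+\psi^\flat$, where
\[
\psi^\sharp(t)=\lambda\int_0^tU(t-s)B^*b\,\psi_{n-2}(s)\,\dd s .
\]
By \eqref{eqhier} we have $\lambda\|b\psi_{n-2}\|_{L^2(0,T_\lambda)}\le\sqrt{nT}$. Then \eqref{Bstar} and Lemmas \ref{kato} and \ref{retard} give
\[
\sup_{t\le T_\lambda}\|\psi^\sharp(t)\|\le Cn^2,\qquad\|B\psi^\sharp\|_{L^2(0,T_\lambda)}\le Cn^{7/2}.
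\]
The other part satisfies $\psi^\flat(0)=0$ and $\dot\psi^\flat=\A_0\psi^\flat+g$, with
\[
g=-\lambda b^*B\psi_{n+2},\qquad\|g\|_{L^1(0,T_\lambda)}\le\sqrt{nT}\,y_{n+2}.
\]
Since $\|\psi_n\|\le1$, we also have $\|\psi^\flat(t)\|\le Cn^2$. It is essential that this bound does not invol a factor $y_{n+2}$.

Let $\mathsf G=\int_0^\infty U(-u)B^*BU(u)\,\dd u$ on $\F_n$. Lemma \ref{kato} gives $0\le\mathsf G\le Cn^3$, and we have $\A_0^*\mathsf G+\mathsf G\A_0=-B^*B$. Hence
\[
\frac{\dd}{\dd t}\langle\psi^\flat,\mathsf G\psi^\flat\rangle=-\|B\psi^\flat\|^2+2\operatorname{Re}\langle\psi^\flat,\mathsf Gg\rangle ,
\]
and after integration $\|B\psi^\flat\|_{L^2(0,T_\lambda)}^2\le Cn^{11/2}y_{n+2}$. Altogether
\[
y_n^2\le Cn^7(1+y_{n+2}).
\]
The number $Y=\sup_nn^{-7}y_n$ is finite by the trivial bound. The last inequality gives $Y^2\le C(1+Y)$, so $Y\le C$.
\end{proof}

\section{Duhamel formula and closure of the hierarchy}\label{secduh}

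We define an approximate solution by replacing the last term of \eqref{eqhier} with a damping. For odd $n$, and with $\varphi_{-1}=0$,
\begin{equation}\label{phi}
\dot\varphi_n=\Big(\A_0-\lambda^2\sum_{j=1}^n\Theta(k_j)\Big)\varphi_n+\lambda B^*b\,\varphi_{n-2},\qquad\varphi_n(0)=\psi_n(0).
\end{equation}
This system is triangular. We have $\varphi_1(t)=U_\lambda(t)f$, and by \eqref{Bstar}, for $n\ge3$,
\begin{equation}\label{duh}
\varphi_n(t)=\lambda\tbinom n3^{-1/2}\sum_J\int_0^tU_\lambda(s)V_J\,b\varphi_{n-2}(t-s)\,\dd s .
\end{equation}
In this section and in Proposition \ref{wigner}, constants may depend on $n$ and on the test functions, but never on $\lambda$. Lemma \ref{kato} and an induction give, for $t,t'\in[0,T_\lambda]$,
\begin{equation}\label{slow}
\|\varphi_n(t)\|\le C,\qquad\|\varphi_n(t')-U(t'-t)\varphi_n(t)\|\le C\lambda|t'-t| .
\end{equation}
The second estimate follows from the first and \eqref{phi}.

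We first show that two particles are rarely at a prescribed distance. Let $\Pi_r$ be the multiplication by the indicator function of $\{x_i-x_j=r\}$, for two given particles $i\ne j$.

\begin{lemma}\label{pairs}
Uniformly in $r\in\Z^d$ and in the Fourier multipliers $\mu$ of norm at most $1$,
\[
\lambda^2\int_0^{T_\lambda}\|\Pi_r\,\mu\,\varphi_n(t)\|^2\dd t\le C\lambda^{1/12}.
\]
\end{lemma}
\begin{proof}
A pair with total momentum zero does not disperse, so we isolate this region with $\chi=\chi_\delta(k_i+k_j)$. We claim that
\begin{equation}\label{small}
\sup_{t\le T_\lambda}\|\chi\varphi_n(t)\|\le C\delta^{1/6}.
\end{equation}
Apply $\chi$ to \eqref{duh}. If $J$ meets $\{i,j\}$, which is always the case for $n=3$, we use Lemma \ref{kato} with this $\chi$. Otherwise $\chi$ commutes with $V_J$ and acts on two particles of $\varphi_{n-2}$. We then use the lemma without cut-off, together with \eqref{small} at the level $n-2$. This proves the claim.

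At fixed $K=k_i+k_j$, the operator $\Pi_rU(t)\Pi_r$ has norm
\[
\Big|\int e^{-it(\omega(k)+\omega(K-k))}\dd k\Big|\le\big|J_0\big(4t\sin(K^{(1)}/2)\big)\big| .
\]
On the support of $1-\chi$ this is at most $C(\delta|t|)^{-1/2}$. Arguing as in Lemma \ref{kato}, we get for every $\Psi$
\[
\frac1L\int_0^L\|\Pi_r(1-\chi)U(t)\Psi\|^2\dd t\le C(\delta L)^{-1/2}\|\Psi\|^2 .
\]
Now divide $[0,T_\lambda]$ into intervals of equal length $L\simeq\lambda^{-1/2}$. On each of them, replace $\varphi_n$ by a free solution using \eqref{slow}. As $\mu$ commutes with $\chi$ and $U(t)$, the quantity in the statement is at most
\[
C\big(\delta^{1/3}+(\delta L)^{-1/2}+\lambda^2L^2\big).
\]
We conclude by taking $\delta=\lambda^{1/4}/4$.
\end{proof}

Let $\sm(k_1,\dots,k_n)$ be a trigonometric polynomial with values in the operators on $(\C^4)^{\otimes n}$. We set
\[
B_\sm=\tbinom n3^{1/2}V_I^*\sm,\qquad\Theta_\sm=\int_0^\infty V_I^*\sm\,U(s)V_IU(-s)\,\dd s .
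\]
The integral converges in norm by \eqref{eqdisp}. It is the continuous multiplier
\begin{equation}\label{Thetam}
\Theta_\sm(k,k_4,\dots,k_n)=\int_0^\infty\dd s\int\iota^*\sm(k_1,\dots,k_n)\,\iota\ e^{is\Omega}\,\dd k_1\dd k_2 .
\end{equation}
For $\sm=1$ we recover $B$ and $\Theta\otimes1$. The next result says that three particles found close together have just been created together.

\begin{proposition}\label{closure}
For every odd $n\ge3$ and every such $\sm$,
\[
\lim_{\lambda\to0}\big\|B_\sm\varphi_n-\lambda\,\Theta_\sm\,b\varphi_{n-2}\big\|_{L^2(0,T_\lambda)}=0 .
\]
In particular $\|B_\sm\varphi_n\|_{L^2(0,T_\lambda)}$ stays bounded as $\lambda\to0$.
\end{proposition}
\begin{proof}
By linearity we may assume that $\sm=\bigotimes_je^{ir_j\cdot k_j}M_j$, with matrices $\|M_j\|\le1$. The induction has to keep track of future encounters as well. For $u,t\ge0$ with $u+t\le T_\lambda$, formula \eqref{duh} gives
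\[
B_\sm U_\lambda(u)\varphi_n(t)=\sum_JS_J(u,t),\qquad
S_J(u,t)=\lambda\int_0^tV_I^*\sm\,U_\lambda(u+s)V_J\,b\varphi_{n-2}(t-s)\,\dd s .
\]
By Lemma \ref{disp} we have $\|V_I^*\sm U_\lambda(s)V_I\|\le C\jp s^{-3/2}$, and thus
\begin{equation}\label{SI}
\|S_I(u,t)\|\le C\lambda\jp u^{-1/2}.
\end{equation}
We prove by induction on $n$ that, for all $\sm$ of the above form,
\[
e_n(\sm):=\sup_{0\le u\le T_\lambda}\Big\|\sum_{J\ne I}S_J(u,\cdot)\Big\|_{L^2(0,T_\lambda-u)}\longrightarrow0 .
\]
For $n=3$ the sum is empty.

\emph{Overlapping triples.} We apply \eqref{over} with $K=\sm U_\lambda(u+s)$. If $|I\cap J|=1$, the two particles of $I\setminus J$ are at the same site, and the kernel is bounded by $\|q_{u+s}\|_{\ell^\infty}$. If $|I\cap J|=2$, we sum over $r=x-y$, and the squared kernel has sum at most $\|q_{u+s}\|_{\ell^4}^4$. In both cases Lemmas \ref{pairs} and \ref{disp} give
\[
\lambda\big\|V_I^*\sm\,U_\lambda(u+s)V_J\,b\varphi_{n-2}(\cdot)\big\|_{L^2(0,T_\lambda)}\le C\lambda^{1/24}\jp{u+s}^{-1}.
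\]
By Minkowski's inequality, the contribution of $J$ to $e_n(\sm)$ is $\mathcal O(\lambda^{1/24}|\log\lambda|)$.

\emph{Disjoint triples.} We use \eqref{disj} and, at fixed $(u,t)$, the damped version of Lemma \ref{kato} in the variable $s$. With $\sm'=\sm_I\otimes1$, this gives
\[
\|S_J(u,t)\|^2\le C\lambda^2\int_0^t\|B_{\sm'}U_\lambda(u+s)\varphi_{n-2}(t-s)\|^2\dd s .
\]
Here we relabelled the particles of $\varphi_{n-2}$ by antisymmetry. We also inserted $U_\lambda(u+s)$ on its particles outside $I$, which costs a constant because the inverse is bounded for $u+s\le T_\lambda$. We integrate in $t$ and use \eqref{SI} at the level $n-2$:
\begin{align*}
\|S_J(u,\cdot)\|_{L^2(0,T_\lambda-u)}^2
&\le C\lambda^2\int_0^{T_\lambda}\|B_{\sm'}U_\lambda(u')\varphi_{n-2}\|^2_{L^2(0,T_\lambda-u')}\,\dd u'\\
&\le C\lambda^2\int_0^{T_\lambda}\big(e_{n-2}(\sm')^2+\jp{u'}^{-1}\big)\,\dd u' .
\end{align*}
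This tends to $0$ by the induction hypothesis. Hence $e_n(\sm)\to0$.

\emph{The main term.} In $S_I(0,t)$ we replace $U_\lambda(s)$ by $U(s)$, and $\varphi_{n-2}(t-s)$ by $U(-s)\varphi_{n-2}(t)$. By \eqref{slow} and Lemma \ref{disp}, the integrand changes by at most $C\min(\jp s^{-3/2},\lambda s)$. Extending the integral to $s=\infty$, we get
\[
\|S_I(0,t)-\lambda\Theta_\sm b\varphi_{n-2}(t)\|\le C\lambda\int_0^\infty\min(\jp s^{-3/2},\lambda s)\,\dd s+C\lambda\jp t^{-1/2}.
\]
The right-hand side tends to $0$ in $L^2(0,T_\lambda)$.
\end{proof}

\section{Passage to the kinetic limit}

\begin{proposition}\label{wigner}
Let $z(x)$ be a finite sum of terms $e^{i\xi\cdot x}z_\xi$ with $\xi\in\R^d$, and let $F_n$ be given by \eqref{Fn}. For every odd $n$ and every $\tau\le T$,
\[
\lim_{\lambda\to0}\big\langle\varphi_n(\tau/\lambda^2),\Gamma(z)\varphi_n(\tau/\lambda^2)\big\rangle=\int\big\langle\hat f(k),F_n(\tau,0,k)\hat f(k)\big\rangle\,\dd k .
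\]
\end{proposition}
\begin{proof}
We call symbol a finite sum $\sa(x,k)=\sum_\xi e^{i\xi\cdot x}\sa_\xi(k)$ over $\xi\in(\R^d)^n$, where the $\sa_\xi$ are continuous on $(\T^d)^n$ with values in the operators on $(\C^4)^{\otimes n}$. We set
\[
\mathrm{Op}\,\sa=\sum_\xi e^{i\lambda^2\xi\cdot x}\sa_\xi(k),\qquad
W_n(\tau;\sa)=\big\langle\varphi_n,(\mathrm{Op}\,\sa)\varphi_n\big\rangle\big|_{t=\tau/\lambda^2},
\]
so that $|W_n(\tau;\sa)|\le C\sum_\xi\|\sa_\xi\|_\infty$. Let $\mathcal D=\sum_j(v(k_j)\cdot\nabla_{x_j}-\nu(k_j))$. If $\sa$ is symmetric under permutations of the particles, we define the symbol of $n-2$ particles
\[
\Q_1\sa\big((x,k),\dots\big)=\int\iota^*\sa\big((x,k_1),(x,k_2),(x,k_3),\dots\big)\iota\ \dd\sigma_k ,
\]
and we let $\Q_j\sa$ be the same symbol with $(x,k)$ in the $j$-th slot. We claim that for symmetric $\sa$, uniformly in $\tau\le T$,
\begin{equation}\label{forward}
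W_n(\tau;\sa)=W_n(0;\sa)+\int_0^\tau\Big[W_n(s;\mathcal D\sa)+\sum_{j=1}^{n-2}W_{n-2}(s;\Q_j\sa)\Big]\dd s+o(1).
\end{equation}

For a fixed finite set of frequencies $\xi$, each term is bounded by $C\sum\|\sa_\xi\|_\infty$. Taking Fej\'er means, we may therefore assume that the $\sa_\xi$ are trigonometric polynomials. We differentiate $W_n$ in $t$ using \eqref{phi}, and we use the rule $\mu(k)e^{i\lambda^2\xi\cdot x}=e^{i\lambda^2\xi\cdot x}\mu(k+\lambda^2\xi)$. The first term of \eqref{phi} multiplies $\sa_\xi$ by
\[
\sum_j\Big[i\omega(k_j+\lambda^2\xi_j)-i\omega(k_j)-\lambda^2\overline{\Theta(k_j+\lambda^2\xi_j)}-\lambda^2\Theta(k_j)\Big]
=\lambda^2\sum_j\big[i\xi_j\cdot v(k_j)-\nu(k_j)\big]+o(\lambda^2).
\]
This gives the term $\mathcal D\sa$. As $\mathrm{Op}\,\sa$ and its adjoint preserve $\F_n$, the second term of \eqref{phi} contributes
\begin{equation}\label{two}
\lambda\big\langle b\varphi_{n-2},B(\mathrm{Op}\,\sa)\varphi_n\big\rangle+\lambda\big\langle B(\mathrm{Op}\,\sa)^*\varphi_n,b\varphi_{n-2}\big\rangle .
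\end{equation}
With $\xi'=(\xi_1+\xi_2+\xi_3,\xi_4,\dots,\xi_n)$ we have
\[
B\,\mathrm{Op}\,\sa=\sum_\xi e^{i\lambda^2\xi'\cdot x}B_{\sa_\xi},\qquad
B(\mathrm{Op}\,\sa)^*=\sum_\xi e^{-i\lambda^2\xi'\cdot x}B_{\sa_\xi^*(\cdot-\lambda^2\xi)} .
\]
The finitely many Fourier coefficients of $\sa_\xi^*(\cdot-\lambda^2\xi)$ converge to those of $\sa_\xi^*$. Moreover $\lambda\|b\varphi_{n-2}\|_{L^2(0,T_\lambda)}\le C$. By Proposition \ref{closure} and the Cauchy--Schwarz inequality, \eqref{two} is thus equal, up to $o(1)$ in $L^1(0,T_\lambda)$, to
\[
\lambda^2\sum_\xi\Big\langle b\varphi_{n-2},\big[e^{i\lambda^2\xi'\cdot x}\Theta_{\sa_\xi}+(\Theta_{\sa_\xi^*})^*e^{i\lambda^2\xi'\cdot x}\big]b\varphi_{n-2}\Big\rangle .
\]
The exponential commutes with a continuous multiplier up to $o(1)$. By \eqref{Thetam} and \eqref{sigmat},
\[
\Theta_{\sa_\xi}+(\Theta_{\sa_\xi^*})^*=\int\iota^*\sa_\xi\,\iota\ \dd\sigma_k .
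\]
We obtain $\lambda^2(n-2)W_{n-2}(\Q_1\sa)$, which equals $\lambda^2\sum_jW_{n-2}(\Q_j\sa)$ by antisymmetry. This proves \eqref{forward}.

The error in \eqref{forward} is a linear functional $\varepsilon_\lambda(\tau;\sa)$, uniformly bounded for a fixed set of frequencies. If $\sa(s)$ is a $C^1$ path of symmetric symbols with such a fixed set, the product rule gives \eqref{forward} with the additional term $W_n(s;\partial_s\sa)$ under the integral. The new error is $\varepsilon_\lambda(\tau;\sa(\tau))-\int_0^\tau\varepsilon_\lambda(s;\partial_s\sa)\,\dd s$, and it tends to $0$ by dominated convergence.

We apply this at each odd level $\ell\le n$ to
\[
\sa^\ell(s)=\sum_{n_1+\dots+n_\ell=n}F_{n_1}(\tau-s)\otimes\dots\otimes F_{n_\ell}(\tau-s).
\]
By \eqref{Fn} and Lemma \ref{lemsigma} these are paths of the required kind, and
\[
\partial_s\sa^\ell+\mathcal D\sa^\ell+\sum_j\Q_j\sa^{\ell+2}=0,\qquad\sa^{n+2}=0 .
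\]
When we sum over $\ell$, the integrals cancel. At $s=\tau$ only $\sa^n=z^{\otimes n}$ is non-zero. At $s=0$ only $\varphi_1=f$ is non-zero. Therefore
\[
W_n(\tau;z^{\otimes n})=\langle f,(\mathrm{Op}\,F_n(\tau))f\rangle+o(1).
\]
The result follows because $e^{i\lambda^2\xi\cdot x}\to1$ strongly on $\h$.
\end{proof}

\noindent\underline{End of the proof of Theorem \ref{th1}.}

Fix an odd $M$ and let $\Phi=\sum_{n\le M}\varphi_n$. On $\F_n$ we have $b^*(\Theta\otimes1)b=\sum_j\Theta(k_j)$. Hence \eqref{phi} gives
\[
\dot\Phi-\A\Phi=\lambda\sum_{3\le n\le M}b^*\big(B\varphi_n-\lambda(\Theta\otimes1)b\varphi_{n-2}\big)-\lambda^2\sum_{j=1}^M\Theta(k_j)\varphi_M-\lambda B^*b\,\varphi_M .
\]
Since $\A$ is skew-adjoint, $\frac{\dd}{\dd t}\langle\psi,\Phi\rangle=\langle\psi,\dot\Phi-\A\Phi\rangle$, and $\langle\psi,\Phi\rangle=1$ at $t=0$. The first sum tends to $0$ in $L^1(0,T_\lambda)$ by Proposition \ref{closure}. In the last term we move $B^*$ onto $\psi_{M+2}$ and use Proposition \ref{apriori}. For $t\le T_\lambda$ this yields
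\[
|\langle\psi(t),\Phi(t)\rangle-1|\le CM^{8}\Big(\lambda^2\int_0^{T_\lambda}\|\varphi_M(s)\|^2\dd s\Big)^{1/2}+o(1),
\]
where $C$ does not depend on $M$, and $o(1)$ refers to $\lambda\to0$ at fixed $M$.

Proposition \ref{wigner} with $z=1$ shows that $\|\varphi_n(\tau/\lambda^2)\|^2\to\Prob(N_\tau=n)$, and the convergence is bounded by \eqref{slow}. In particular $\lim\|\Phi(\tau/\lambda^2)\|\le1$. By \eqref{mom} we have $\Prob(N_\tau=M)\le CM^{-20}$ for $\tau\le T$. We conclude that
\begin{equation}\label{norm}
\limsup_{\lambda\to0}\Big\|\psi(\tau/\lambda^2)-\sum_{n\le M}\varphi_n(\tau/\lambda^2)\Big\|^2\le CM^{-2}.
\end{equation}
Letting $M\to\infty$, we obtain the second statement of the theorem. Since $\|\Gamma(z)\|\le1$, Proposition \ref{wigner} also gives \eqref{eqth1} when $z$ is a finite sum of exponentials.

Next let $z$ be continuous and periodic. Its Fej\'er means converge uniformly and have norm at most $1$. At each level $n$, both $z^{\otimes n}$ and $F_n$ depend continuously on $z$ in the uniform norm. The levels above $M$ are controlled by \eqref{norm} and by $\|F_n\|\le\Prob_k(N_\tau=n)$. So \eqref{eqth1} holds for such $z$.

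Finally, by the Lieb--Robinson bound and an approximation of $f$ by finitely supported vectors, $\psi(\tau/\lambda^2)$ is within $o(1)$ of a vector whose particles all lie in $\{\lambda^2|x|\le v_0\tau+1\}$. Likewise $F(\tau,0,\cdot)$ depends only on the values of $z$ in $\{|x|\le\tau\max|v|\}$. We may therefore replace a general $z$ by a continuous periodic function of norm at most $1$ that agrees with it on a large ball. As $T$ is arbitrary, the theorem is proved. \qed

\section{The Lyapunov exponent}\label{secgrowth}

We now prove Theorem \ref{th2}, beginning with the spectral statement.

\begin{lemma}\label{spec}
The operator $3\K-\nu$ is self-adjoint on $L^2(\T^d)$. The top $\kappa$ of its spectrum satisfies the bounds of Theorem \ref{th2}, and is an eigenvalue with a continuous, strictly positive eigenfunction $h$.
\end{lemma}
\begin{proof}
By \eqref{sigmat}, $\K$ has the kernel
\[
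\K(k,k_1)=\int_\R e^{it(\omega(k)-\omega(k_1))}\,\widehat{p_t^2}(k-k_1)\,\dd t .
\]
Since $\|\widehat{p_t^2}\|_{L^2}=\|p_t\|_{\ell^4}^2$ is integrable, this integral converges in $L^2(\dd k_1)$, uniformly in $k$. So $\K$ is a Hilbert--Schmidt operator and maps $L^2$ to continuous functions. It is self-adjoint because $p_t$ is real, and its kernel is non-negative.

It follows that the essential spectrum of $3\K-\nu$ lies in $(-\infty,0]$. On the other hand, by Parseval's identity,
\[
\kappa\ge\langle1,(3\K-\nu)1\rangle=2\int\nu\,\dd k=2\int_\R\sum_xp_t(x)^4\,\dd t>0 .
\]
Thus $\kappa$ is an eigenvalue. The modulus $h$ of an eigenfunction also maximizes the quadratic form, so it is an eigenfunction too. The identity $h=3\K h/(\kappa+\nu)$ shows that $h$ is continuous, and Lemma \ref{lemsigma} then shows that $h>0$. Evaluating this identity at a maximum of $h$ gives $\kappa\le2\max\nu$.
\end{proof}

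\noindent\emph{Proof of (i).} The process $Z_\tau=e^{-\kappa\tau}\sum_{i\le N_\tau}h(K_i(\tau))$ is a positive martingale, and $Z_\tau$ is comparable to $e^{-\kappa\tau}N_\tau$. Its jumps are $\mathcal O(e^{-\kappa\tau})$ and occur at a rate at most $CN_\tau$. Hence
\[
\E_kZ_\tau^2\le h(k)^2+C\int_0^\tau e^{-2\kappa s}\,\E_kN_s\,\dd s\le C ,
\]
uniformly in $k$ and $\tau$. So $Z_\tau$ converges almost surely and in $L^2$ to a limit $Z_\infty$ of mean $h(k)$.

Let $\rho=\sup_k\Prob_k(Z_\infty=0)$. The Cauchy--Schwarz inequality gives $\rho\le1-(\min h)^2/C<1$. Since $\nu>0$, the first particle branches almost surely, and $Z_\infty$ vanishes only if the limits attached to its three children all vanish. Therefore $\rho\le\rho^3$, and so $\rho=0$. Almost surely, then,
\[
0<\inf_{\tau\ge0}e^{-\kappa\tau}N_\tau\le\sup_{\tau\ge0}e^{-\kappa\tau}N_\tau<\infty .
\]
Together with the second statement of Theorem \ref{th1}, this proves (i).

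\medskip
\noindent\emph{Proof of (ii).} Conditioning on the first branching gives $m(\tau,0,k)=\E_k\sum_ig(X_i(\tau))$. By Theorem \ref{th1} and \eqref{mckean},
\[
\lim_{\lambda\to0}\frac{1-\mathcal E^\lambda(\tau;e^{-\theta g})}{\theta}=\E\,\frac{1-\exp\big(-\theta\sum_ig(X_i(\tau))\big)}{\theta}.
\]
Monotone convergence as $\theta\downarrow0$ gives the equality in (ii).

For a set $S$ of odd cardinality, $\{\gamma_{x\alpha},\gamma_S\}$ equals $2\gamma_{x\alpha}\gamma_S$ if $(x,\alpha)\in S$, and vanishes otherwise. Hence
\[
\sum_xg(\lambda^2x)\,\mathcal C^\lambda(t,x)=\sum_n\Big\langle\psi_n(t),\sum_{j=1}^ng(\lambda^2x_j)\,\psi_n(t)\Big\rangle\ge\frac{1-\mathcal E^\lambda(\lambda^2t;e^{-\theta g})}{\theta},
\]
because $s\ge(1-e^{-\theta s})/\theta$. Letting $\lambda\to0$ and then $\theta\downarrow0$, we obtain the inequality in (ii).

Finally, for $g=1$ we have $m=\E_kN_\tau$. The identity $\E_kZ_\tau=h(k)$ then gives the last assertion, with $c=\min h/\max h$. \qed

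\end{document}
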